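\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Past}{\operatorname{Past}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\WUSF}{\mathsf{WUSF}}

\title{Uniqueness of the measure of maximal entropy\\ for the critical Abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the critical Abelian sandpile on $\Z^d$, $d\geq 2$, has a unique measure of maximal entropy and that this measure is Bernoulli, settling the case left open by Schmidt and Verbitskiy (Comm.\ Math.\ Phys.\ 2009). Uniqueness holds more generally on every amenable group that is not virtually cyclic. We also prove that, on any infinite graph, the sandpile dynamics has at most one stationary measure with finite avalanches. The proofs adapt the method by which Halberstam and Hutchcroft proved the Diaconis--Freedman conjecture: we pass to spanning forests, with the burning bijection in place of the BEST bijection, and expose the forest from the outside in.
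\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite simple graph, and write $\deg_F(x)$ for the number of neighbours of $x$ in a set $F$. A \textbf{sandpile} on $\Lambda\subseteq V$ is a function $h:\Lambda\to\{0,1,2,\ldots\}$, and is \textbf{stable} if $h(x)<\deg(x)$ for every $x$. A vertex carrying at least $\deg(x)$ grains may \textbf{topple}, passing one grain to each neighbour. In the \emph{Abelian sandpile model} \cite{BTW,Dhar} on a finite set $\Lambda$, one repeatedly adds a grain at a random vertex and topples until the sandpile is stable, discarding grains that leave $\Lambda$. The basic theorem of the subject, due to Dhar and Majumdar \cite{Dhar,MD}, identifies the stationary distribution of this chain. Call a finite non-empty set $F$ \textbf{forbidden} for $h$ if
\[
h(x)<\deg_F(x)\qquad\text{for every }x\in F,
\]
and call a stable sandpile \textbf{recurrent} if it has no forbidden set. The stationary distribution is then the uniform measure $\nu_\Lambda$ on the set $\cR_\Lambda$ of recurrent sandpiles on $\Lambda$. See \cite{Jarai} for further background.

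Recurrence also makes sense for infinite $\Lambda$, and we write $\cR=\cR_V$. On $\Z^d$ with $d\geq2$, the measures $\nu_\Lambda$ converge as $\Lambda\uparrow\Z^d$ to a translation-invariant measure $\nu$ on $\cR$, known as the \textbf{sandpile measure}. This was proved by Athreya and J\'arai \cite{AJ} and J\'arai and Redig \cite{JR}. J\'arai and Werning \cite{JW} extended it to every graph whose wired uniform spanning forest has one-ended trees, a class that includes the Cayley graphs of all groups that are not virtually cyclic.

It is natural to ask whether $\nu$ can be characterised without reference to an approximation. When $G$ is a Cayley graph of an amenable group $\Gamma$, the space $\cR$ is a subshift, and each $\Gamma$-invariant probability measure $\mu$ on it has an \textbf{entropy}
\[
\ent(\mu)=\lim_{n\to\infty}\frac{H(\mu|_{\Lambda_n})}{|\Lambda_n|}.
\]
Here $H$ is Shannon entropy and $(\Lambda_n)$ is any F{\o}lner sequence, that is, a sequence of finite sets whose boundaries have size $o(|\Lambda_n|)$. Schmidt and Verbitskiy \cite{SV} studied this subshift on $\Z^d$. For the \emph{dissipative} model, in which grains are lost at every toppling, they proved that the measure of maximal entropy is unique and Bernoulli. They left open the original, \emph{critical} model.

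\begin{problem}
Let $d\geq 2$. Does the space of recurrent sandpiles on $\Z^d$ have a unique measure of maximal entropy, and is this measure Bernoulli?
\end{problem}

Several related results are known. Schmidt and Verbitskiy constructed equivariant maps from $\cR$ to a compact group, the \emph{harmonic model}, which send every measure of maximal entropy to Haar measure, but this does not distinguish such measures from one another. Sheffield \cite{Sheffield}, following Burton and Pemantle \cite{BP}, proved the corresponding uniqueness theorem for spanning forests. For $d\leq4$, the measure $\nu$ is a factor of the uniform spanning tree \cite{AJ}, so that its Bernoulli property follows from known results. For $d\geq5$, the forest has infinitely many trees, and the description of $\nu$ in \cite{JR} requires an additional random ordering of them. Gamlin and J\'arai \cite{GJ} coded $\nu$ by the forest alone in every dimension, but their coding is not equivariant. Finally, uniqueness can fail: J\'arai and Lyons \cite{JL} proved that the ladder $\Z\times\{0,1\}$ has two ergodic measures of maximal entropy. To our knowledge, uniqueness has remained open for every $d\geq2$, and the Bernoulli property for every $d\geq5$.

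\medskip

We answer both questions positively.

\begin{theorem}\label{thm:main}
Let $G$ be a Cayley graph of a finitely generated amenable group that is not virtually cyclic. Then $\nu$ is the unique measure of maximal entropy on $\cR$. Its entropy is $\lim_n|\Lambda_n|^{-1}\log|\cR_{\Lambda_n}|$, and it is a factor of an i.i.d.\ process. In particular, on $\Z^d$ with $d\geq2$, the measure of maximal entropy is unique and is isomorphic to a Bernoulli shift.
\end{theorem}

Our method comes from the proof of the Diaconis--Freedman conjecture by Halberstam and Hutchcroft \cite{HH}, which in turn draws on \cite{Hutchcroft,HN}. They encode an Eulerian path by a spanning forest and run Wilson's algorithm starting from all the vertices outside a large set. When the trees are one-ended, this first stage leaves a large region untouched, and in that region the forest has wired boundary conditions whatever happened outside.

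The obstacle to doing the same for sandpiles is that the heights depend on the lengths of the paths to the root, so that they retain information about the outside. We observe that this information affects \emph{which} bijection relates forests to sandpiles in the untouched region, but not the law of the sandpile there (Lemma~\ref{lem:outside}). This observation underlies all of our results.

\subsection{Uniqueness of proper Gibbs measures}

The method also gives a uniqueness theorem requiring neither symmetry nor amenability. A probability measure on $\cR$ is a \textbf{Gibbs measure} if, for each finite set $Q$, the conditional law of $h|_Q$ given $h|_{V\setminus Q}$ is uniform on the sandpiles on $Q$ that make $h$ recurrent. We say that $Q$ \textbf{blocks} a finite set $F$ disjoint from $Q$ if
\[
h(y)<\deg_{F\cup Q}(y)\qquad\text{for every }y\in F.
\]
The \textbf{shadow} $W_Q(h)$ is the union of $Q$ with all the sets that it blocks. It depends only on the heights outside $Q$. By analogy with \cite{HH}, we call a Gibbs measure \textbf{proper} if every finite set has a finite shadow almost surely.

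\begin{theorem}\label{thm:Gibbs}
Let $G$ be an infinite, connected, locally finite graph. There is at most one proper Gibbs measure on $\cR$. One exists if and only if every tree of the wired uniform spanning forest of $G$ is one-ended almost surely, in which case it is $\nu$.
\end{theorem}

The new content here is uniqueness and the necessity of one-endedness. Existence follows from the construction of \cite{JW}.

\subsection{Stationary measures and invariant Gibbs measures}

We now give two further characterisations of $\nu$. Let $\Delta u(x)=\deg(x)u(x)-\sum_{y\sim x}u(y)$, so that toppling each vertex $x$ a total of $u(x)$ times replaces $h$ by $h-\Delta u$. Suppose that $h$ is a stable sandpile on $V$ and that $n:V\to\{0,1,\ldots\}$ has finite support. If $h+n$ can be stabilised by finitely many topplings, we write $a^nh$ for the result, which does not depend on the order of the topplings \cite{Dhar}. We abbreviate $a^{\delta_x}$ to $a_x$.

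Fix a probability distribution $\varphi$ on $V$ with full support. A probability measure $\mu$ on stable sandpiles is \textbf{stationary with finite avalanches} if each $a_x$ is defined $\mu$-a.s.\ and $\mu=\sum_x\varphi(x)(a_x)_*\mu$. J\'arai and Redig \cite{JR} proved that $\nu$ has this property on $\Z^d$ when $d\geq3$.

\begin{corollary}\label{cor:stationary}
On any infinite, connected, locally finite graph, at most one measure is stationary with finite avalanches. On $\Z^d$ with $d\geq3$, the unique such measure is $\nu$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:stationary} given Theorem~\ref{thm:Gibbs}]
We show that any such $\mu$ is a proper Gibbs measure.

\emph{Invariance.} This step is the usual Choquet--Deny argument. Since $(a_x)_*\mu\leq\mu/\varphi(x)$, every $a^n$ is defined a.s. Running the chain for a Poisson$(s)$ number of steps gives $\mu=\mathbb{E}[a^n_*\mu]$, where the $n(x)$ are independent Poisson$(s\varphi(x))$ variables. Hence $(a_x)_*\mu=\mathbb{E}[a_*^{n+\delta_x}\mu]$. The total variation distance between the laws of $n$ and $n+\delta_x$ tends to zero as $s\to\infty$, so every $a_x$, and thus every $a^n$, preserves $\mu$.

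\emph{Recurrence.} For a finite non-empty set $F$, let $n_F=\sum_{x\in F}\deg(x)\delta_x$. Every vertex of $F$ topples when $a^{n_F}$ is applied. The vertex $x\in F$ whose last toppling is earliest later receives a grain from each of its neighbours in $F$, and so finishes with at least $\deg_F(x)$ grains. By invariance, $F$ is a.s.\ not forbidden, and so $\mu(\cR)=1$.

\emph{The Gibbs property.} Suppose that $h,h'\in\cR$ satisfy $h'=h-\Delta u$ for a finitely supported integer function $u\neq0$. Exchanging $h$ and $h'$ if necessary, we may assume that $\max u>0$. On the set $F$ where this maximum is attained we have $\Delta u\geq\deg-\deg_F$, so that $F$ is forbidden for $h'$, a contradiction. Thus $a^n$ is injective on the part of $\cR$ where it is defined. It follows that $\mu(a^nA)=\mu(A)$ for each Borel subset $A$ of this part. (The image is Borel because $a^n$ acts by a translation on each of countably many Borel pieces.)

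Now let $\zeta$ be a stable sandpile on a finite set $Q$, and let $\zeta^*=\deg-1$ on $Q$. Let $B$ be a Borel set of sandpiles on $V\setminus Q$ with $\{\zeta\}\times B\subseteq\cR$. The map $a^{\zeta^*-\zeta}$ sends $\{\zeta\}\times B$ onto $\{\zeta^*\}\times B$, so these sets have equal measure. Hence all the admissible choices of $\zeta$ have the same conditional probability.

\emph{Properness.} Let $Q$ be finite. The image of $\cR$ under $a^{n_Q}$ has full measure. So, almost surely, $h=h'+n_Q-\Delta u$ with $h'\in\cR$ and with $u\geq0$ having finite support $S\supseteq Q$. If $Q$ blocks $F$ for $h$, then each $y\in F\setminus S$ satisfies
\[
h'(y)=h(y)-\sum_{z\sim y}u(z)<\deg_{F\cup Q}(y)-\deg_S(y)\leq\deg_{F\setminus S}(y).
\]
Since $h'$ is recurrent, $F\setminus S$ is empty. Thus $W_Q(h)\subseteq S$ is finite.
\end{proof}

For translation-invariant measures on $\Z^d$, we can dispense with properness.

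\begin{corollary}\label{cor:invariant}
For $d\geq2$, the only translation-invariant Gibbs measure on $\Z^d$ is $\nu$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:invariant} given Theorems~\ref{thm:main} and \ref{thm:Gibbs}]
Theorem~\ref{thm:Gibbs} shows that $\nu$ is Gibbs. For uniqueness, let $\Lambda_n=[-n,n]^d$, and note that the shell $\Sigma=\Lambda_n\setminus\Lambda_{n-1}$ is connected. Given $h\in\cR$, form $h'$ by setting the heights on $\Sigma$ to $2d-1$ and replacing $h|_{\Lambda_{n-1}}$ by any element of $\cR_{\Lambda_{n-1}}$.

We claim that $h'\in\cR$. A forbidden set $F$ for $h'$ must meet $\Sigma$, since otherwise its part inside or outside the shell would be forbidden on its own. Each vertex of $F\cap\Sigma$ has all its neighbours in $F$, so $F$ contains $\Sigma$ and all of its neighbours. But then $F\cup\Lambda_n$ is forbidden for $h$, which proves the claim.

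Every Gibbs measure $\mu$ therefore satisfies $H(\mu|_{\Lambda_n})\geq\log|\cR_{\Lambda_{n-1}}|$. If $\mu$ is invariant, then it has maximal entropy and equals $\nu$ by Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
On $\Z^d$, the uniform spanning forest and the harmonic model are Bernoulli \cite{LT,RS}. Both have entropy $\int_{[0,1]^d}\log(2d-2\sum_i\cos2\pi\theta_i)\,\mathrm{d}\theta$, which is also the growth rate of $|\cR_\Lambda|$ \cite{BP,SV}. By Theorem~\ref{thm:main} and the isomorphism theorem \cite{OW87}, the three systems are therefore isomorphic for every $d\geq2$. We do not claim that the particular maps constructed in \cite{SV} are isomorphisms.
\end{remark}

\section{Background}

\subsection{Forests, shadows, and the burning bijection}

\noindent\textbf{Forests.}
Let $G'$ be a subgraph of $G$ and let $\Lambda$ be a finite set of its vertices. Throughout this subsection, degrees and neighbours are those of $G'$. Write $\partial\Lambda$ for the set of vertices outside $\Lambda$ with a neighbour in $\Lambda$. A \textbf{forest} on $\Lambda$ is a map $T:\Lambda\to\Lambda\cup\partial\Lambda$ that has no cycles and sends each vertex to a neighbour, called its \textbf{parent}. We write $\cT_\Lambda(G')$ and $\cR_\Lambda(G')$ for the sets of forests and recurrent sandpiles on $\Lambda$, omitting $G'$ when it is clear.

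The \textbf{future} of $x$ is the path $x,T(x),T^2(x),\ldots$, stopped on leaving $\Lambda$. The \textbf{past} $\Past(Q)$ of $Q\subseteq\Lambda$ is the set of vertices of $\Lambda$ whose futures meet $Q$. The past of a single vertex is connected.

\medskip

\noindent\textbf{Burning with delays.}
Fix an ordering $<_x$ of the neighbours of each vertex $x$. On a Cayley graph we use an ordering of the generators, so that the choice is equivariant. A \textbf{delay} is any function $t:\partial\Lambda\to\{0,1,\ldots\}$. Given $T\in\cT_\Lambda$, extend $t$ to $\Lambda$ by the rule $t(x)=t(T(x))+1$, and define $h=\beta_{\Lambda,t}(T)$ by
\begin{equation}\label{eq:burn}
h(x)=\#\{y\sim x:t(y)\geq t(x)\}+\#\{y\sim x:t(y)=t(x)-1,\ y<_xT(x)\}.
\end{equation}
For $t=0$ this is the burning bijection of Majumdar and Dhar \cite{MD}. Their proof works for any delay, and we include it since this flexibility is essential for us.

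\begin{lemma}\label{lem:burn}
For every delay $t$, the map $\beta_{\Lambda,t}$ is a bijection from $\cT_\Lambda$ to $\cR_\Lambda$.
\end{lemma}

\begin{proof}
The parent of $x$ is not counted in \eqref{eq:burn}, so $h$ is stable. If $x$ minimises $t$ on a non-empty set $F\subseteq\Lambda$, then $h(x)\geq\deg_F(x)$. Hence $h$ is recurrent.

Conversely, given $h\in\cR_\Lambda$, we burn the vertices as follows. Each $y\in\partial\Lambda$ burns at time $t(y)$. An unburnt vertex $x\in\Lambda$ burns at time $s\geq1$ if $h(x)$ is at least the number of its neighbours that have not burnt by time $s-1$. Every vertex burns eventually, since the vertices that never burn would form a forbidden set. The burning times $t(x)$ satisfy
\begin{equation}\label{eq:window}
\#\{y\sim x:t(y)\geq t(x)\}\leq h(x)<\#\{y\sim x:t(y)\geq t(x)-1\},
\end{equation}
where we use stability for the second inequality when $t(x)=1$. So there is exactly one neighbour $T(x)$ with $t(T(x))=t(x)-1$ for which \eqref{eq:burn} holds. This defines a forest that is mapped to $h$.

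Finally, the times associated with any forest mapped to $h$ satisfy \eqref{eq:window}. By induction on $s$ they agree with the burning times, so that this forest is $T$.
\end{proof}

If $\Lambda$ is a disjoint union of sets with no edges between them, then $\cT_\Lambda$ and $\cR_\Lambda$ are the products of the corresponding spaces for those sets, and $\beta_{\Lambda,t}$ acts on each factor separately.

\medskip

\noindent\textbf{Shadows and pasts.}
The next lemma is a decomposition due to Priezzhev \cite{Priezzhev} and J\'arai and Werning \cite{JW}. For a sandpile on $\Lambda$, blocked sets are understood to be subsets of $\Lambda$. We call $W$ \textbf{closed} if it blocks no non-empty set, a condition that involves only the heights outside $W$. For $Q\subseteq W$, let $G'_{W,Q}$ be obtained from $G'$ by deleting the edges that join $W\setminus Q$ to the complement of $W$.

\begin{lemma}\label{lem:shadow}
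Let $Q\subseteq W\subseteq\Lambda$, where $W$ is finite and $\Lambda$ may be infinite, and let $h$ be a stable sandpile on $\Lambda$.
\begin{enumerate}
\item If $W$ is closed, then $h$ is recurrent if and only if $h|_W$ is.
\item The sandpile $h$ is recurrent with $W_Q(h)=W$ if and only if $W$ is closed and $h|_W\in\cR_W(G'_{W,Q})$.
\item If $\Lambda$ is finite, then $\#\{h\in\cR_\Lambda:W_Q(h)=W\}=\#\{T\in\cT_\Lambda:\Past(Q)=W\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $F$ is forbidden or is blocked by $Q$, then $W$ blocks $F\setminus W$. When $W$ is closed, all such sets therefore lie in $W$. This proves (1), and shows that $W_Q(h)\subseteq W$ in this case.

Observe that $h|_W$ is stable in $G'_{W,Q}$ exactly when $Q$ blocks $W\setminus Q$. The ``if'' part of (2) follows. Conversely, suppose that $W_Q(h)=W$. Then $Q$ blocks $W\setminus Q$, since this is a finite union of sets blocked by $Q$. If $W$ blocks $F$, then $Q$ blocks $F\cup(W\setminus Q)$, so $F$ is empty. This proves (2).

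For (3), subtracting $\deg_W$ identifies the stable sandpiles on $\Lambda\setminus W$ for which $W$ is closed with $\cR_{\Lambda\setminus W}(G'-W)$. By (2) and Lemma~\ref{lem:burn}, the left side of (3) equals
\[
|\cT_{\Lambda\setminus W}(G'-W)|\cdot|\cT_W(G'_{W,Q})|.
\]
This counts the forests in which no vertex outside $W$ has its parent in $W$ and every vertex of $W\setminus Q$ has its parent in $W$. These are the forests with $\Past(Q)=W$.
\end{proof}

\subsection{Wilson's algorithm and the wired uniform spanning forest}

We identify $T\in\cT_\Lambda(G)$ with its edge set $\{\{x,T(x)\}:x\in\Lambda\}$. This is a spanning tree of the multigraph formed by merging $V\setminus\Lambda$ to a single vertex. Wilson's algorithm \cite{Wilson} samples a uniform forest by generating the futures of the vertices one at a time, in any order, as loop-erased random walks. We need only the Markov property underlying the algorithm, which we verify directly in Lemma~\ref{lem:outside}.

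We use the following known results. Limits as $\Lambda\uparrow V$ are taken over all finite sets ordered by inclusion, which is equivalent to convergence along every exhaustion.

\begin{enumerate}
\item[(F1)] The uniform element of $\cT_\Lambda$ converges weakly as $\Lambda\uparrow V$ to the \textbf{wired uniform spanning forest} $\WUSF$, all of whose trees are infinite \cite{Pemantle,BLPS}.
\item[(F2)] On a Cayley graph of a group that is not virtually cyclic, every tree of $\WUSF$ is a.s.\ \textbf{one-ended}, meaning that it contains no bi-infinite simple path \cite{Pemantle,BLPS}.
\item[(F3)] If every tree of $\WUSF$ is a.s.\ one-ended, then $\nu_\Lambda$ converges weakly as $\Lambda\uparrow V$ to a measure $\nu$ \cite{JW}. This measure is supported on $\cR$ and is invariant under the automorphisms of $G$.
\item[(F4)] Let $T$ be a uniform spanning tree of a connected multigraph with $k$ vertices. If $N$ is a function of edge sets that changes by at most $1$ when one edge is added or removed, then $\mathbb{P}(N(T)\geq\mathbb{E}N(T)+a)\leq e^{-a^2/(8k)}$ for all $a>0$ \cite{PP}.
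\item[(F5)] On a Cayley graph of an amenable group, $\WUSF$ is a factor of i.i.d.\ \cite{LT}. There is also a factor-of-i.i.d.\ sequence of successively coarser partitions of $V$ into finite cells, such that any two vertices eventually share a cell \cite{OW80}.
\end{enumerate}

In a one-ended tree, we take the parent of each vertex to be the next vertex on its unique infinite simple path. Every vertex then has a finite past.

\section{Proof}

We begin with the resampling lemma in Section~\ref{sec:outside}, and use it to prove Theorem~\ref{thm:Gibbs} in Section~\ref{sec:Gibbs}. In that theorem one-endedness is supplied by properness, much as it is supplied by transience in \cite{HH}. For a measure of maximal entropy we have no such hypothesis, and we use instead a concentration estimate, proved in Section~\ref{sec:conc}. In Section~\ref{sec:fiid} we apply the resampling lemma on infinitely many scales to obtain an explicit equivariant coding of $\nu$. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:main}.

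\subsection{Exposing the forest from the outside}\label{sec:outside}

For a forest $T$ on $\Lambda$ and a set $K\subseteq\Lambda$, define
\[
U_K(T)=\{x\in K:\Past(x)\subseteq K\}.
\]
This is the region left untouched when Wilson's algorithm is run from every vertex of $\Lambda\setminus K$.

\begin{lemma}\label{lem:outside}
Let $K\subseteq\Lambda$ be finite sets of vertices in a subgraph $G'$. Let $T\in\cT_\Lambda$ and put $U=U_K(T)$.
\begin{enumerate}
\item The forests $\tilde T$ that have $U_K(\tilde T)=U$ and agree with $T$ on $\Lambda\setminus U$ are exactly those obtained by replacing $T|_U$ with an arbitrary element of $\cT_U$.
\item There is a delay $t$ on $\partial U$, determined by $U$ and $T|_{\Lambda\setminus U}$, such that $\beta_{\Lambda,0}(\tilde T)|_U=\beta_{U,t}(\tilde T|_U)$ for every such $\tilde T$.
\item If $T$ is uniform on $\cT_\Lambda$ and $h=\beta_{\Lambda,0}(T)$, then, conditionally on $U$, the forest $T|_U$ is uniform on $\cT_U$ and the sandpile $h|_U$ is uniform on $\cR_U$.
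\end{enumerate}
\end{lemma}

\begin{proof}
The set $Z=\Lambda\setminus U$ consists of the vertices of $\Lambda$ in the futures of vertices of $\Lambda\setminus K$. In particular, no vertex of $Z$ has its parent in $U$. Replacing $T|_U$ by another element of $\cT_U$ therefore leaves these futures unchanged and creates no cycle, which gives (1).

The replacement also leaves unchanged the times on $Z\cup\partial\Lambda$, a set that contains $\partial U$. Let $t$ be the restriction of these times to $\partial U$. For $x\in U$, the formula \eqref{eq:burn} involves only the parent of $x$ and the times at $x$ and its neighbours. This gives (2).

For (3), condition on $U$ and $T|_Z$. Then $T|_U$ is uniform by (1), and $h|_U$ is its image under a fixed bijection by (2) and Lemma~\ref{lem:burn}.
\end{proof}

The set $U_K$ can be read off locally from the unoriented forest. For any edge set $\omega$, let $U_K(\omega)$ be the set of $x\in K$ for which some edge $e\in\omega$ at $x$ has the property that the component of $x$ in $\omega\setminus\{e\}$ lies in $K$. This set depends only on the edges of $\omega$ that touch $K$.

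Suppose that $\omega$ is either a forest on some $\Lambda\supseteq K$ or a spanning forest with infinite one-ended trees. Then such an edge $e$ must join $x$ to its parent, and the component in question is $\Past(x)$. So the two definitions agree, and the pair $(U_K,T|_{U_K})$ is the same function of the edges touching $K$ in both cases. Combining this with (F1) and Lemma~\ref{lem:outside} gives the following.

\begin{corollary}\label{cor:outside}
Suppose that $T\sim\WUSF$ has one-ended trees a.s., and let $K$ be finite. Conditionally on $U=U_K(T)$, the forest $T|_U$ is uniform on $\cT_U$.
\end{corollary}

\subsection{Uniqueness of Gibbs measures with finite shadows}\label{sec:Gibbs}

\begin{proof}[Proof of Theorem~\ref{thm:Gibbs}]
Let $h$ be sampled from a proper Gibbs measure $\mu$, and let $(Q_m)$ be finite sets increasing to $V$. Put $W_m=W_{Q_m}(h)$ and $G_m=G_{W_m,Q_m}$. The graphs $G_m$ and $G$ have the same edges touching $Q_m$.

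Fix a finite set $W\supseteq Q_m$. By Lemma~\ref{lem:shadow}(1) and the Gibbs property, $h|_W$ is uniform on $\cR_W(G)$ conditionally on $W$ being closed. It follows from Lemma~\ref{lem:shadow}(2) that $h|_{W_m}$ is uniform on $\cR_{W_m}(G_m)$ conditionally on $W_m$. Applying the inverse of the burning bijection $\beta_{W_m,0}$ of $G_m$, we obtain a forest $T_m$ that is conditionally uniform on $\cT_{W_m}(G_m)$.

If $Q\subseteq Q_m$, then $W_Q(h)\subseteq W_m$, so that $W_Q(h)$ is also the shadow of $Q$ for $h|_{W_m}$ in $G_m$. By Lemma~\ref{lem:shadow}(3), the past of $Q$ in $T_m$ has the same law as $W_Q(h)$. Thus
\begin{equation}\label{eq:tight}
\mathbb{P}\bigl(Q\subseteq U_K(T_m)\bigr)=\mu(W_Q\subseteq K)\qquad\text{whenever }Q\subseteq K\subseteq Q_m.
\end{equation}
Let $U^m=U_{Q_m}(T_m)$. By \eqref{eq:tight} and properness, any fixed finite set lies in $U^m$ with probability tending to $1$. By Lemma~\ref{lem:outside}, conditionally on $U^m$, the restrictions of $T_m$ and $h$ to $U^m$ are uniform on $\cT_{U^m}(G)$ and $\cR_{U^m}(G)$ respectively.

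The statement about $T_m$, together with (F1), shows that $T_m$ converges in distribution to $\WUSF$. Letting $m\to\infty$ in \eqref{eq:tight} gives $\WUSF(x\in U_K)=\mu(W_{\{x\}}\subseteq K)$ for $x\in K$, and this tends to $1$ as $K\uparrow V$. So, almost surely under $\WUSF$, every vertex can be confined to a finite component by deleting one incident edge. No vertex lies on a bi-infinite path, and the trees are one-ended. We may therefore apply (F3), and the statement about $h$ gives
\[
\mu(f)=\lim_{m\to\infty}\mathbb{E}\bigl[\nu_{U^m}(f);\ \text{$U^m$ contains the coordinates on which $f$ depends}\bigr]=\nu(f)
\]
for every local function $f$. Hence $\mu=\nu$.

\medskip

Conversely, suppose that the trees of $\WUSF$ are one-ended, and fix a finite set $Q$. The event $\{\Past(Q)=W\}$ is determined by $(U_W,T|_{U_W})$. By Lemma~\ref{lem:shadow}(3), $\nu_\Lambda(W_Q=W)$ therefore converges to $\WUSF(\Past(Q)=W)$. These limits sum to $1$ over finite sets $W$.

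By Lemma~\ref{lem:shadow}(2), the event $\{W_Q=W\}$ is an intersection of local conditions, each of which is also imposed in every sufficiently large finite volume. Hence
\[
\nu(\{W_Q=W\}\cap C)\geq\limsup_{\Lambda\uparrow V}\nu_\Lambda(\{W_Q=W\}\cap C)
\]
for every local event $C$. Taking $C$ to be the whole space and summing over $W$ shows that shadows are $\nu$-a.s.\ finite, and that equality holds for this choice of $C$. Applying the inequality to a general $C$ and to its complement then shows that the finite-volume probabilities converge to the left side.

Under $\nu_\Lambda$, conditionally on $W_Q=W$, the sandpile $h|_W$ is uniform on $\cR_W(G_{W,Q})$ and independent of the heights outside $W$. The same is consequently true under $\nu$. Since $W_Q$ is a function of $h|_{V\setminus Q}$, conditioning further on $h|_{W\setminus Q}$ and using Lemma~\ref{lem:shadow}(1) gives the Gibbs property.
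\end{proof}

\subsection{Concentration of local statistics}\label{sec:conc}

From now on, $G$ is a Cayley graph of a group $\Gamma$ that is not virtually cyclic, with $\Gamma$ acting on the left. Write $o$ for the identity and $B(x,r)$ for the ball of radius $r$ about $x$. For a local function $f$, let $f_x(h)=f(h(x\,\cdot))$ be its translate to $x$. For a finite set $\Lambda$, let $\Lambda^L=\{x:B(x,L)\subseteq\Lambda\}$. The following theorem does not require amenability.

\begin{theorem}\label{thm:conc}
Let $f$ be a local function with values in $[0,1]$ and let $\varepsilon>0$. There exist $L,C<\infty$ and $c>0$ such that every finite set $\Lambda$ satisfies
\[
\nu_\Lambda\Bigl(\Bigl|\sum_{x\in\Lambda^L}\bigl(f_x-\nu(f)\bigr)\Bigr|>\varepsilon|\Lambda|\Bigr)\leq Ce^{-c|\Lambda|}.
\]
\end{theorem}

\begin{proof}
Put $\delta=\varepsilon/4$. We choose three radii in turn.
\begin{itemize}
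\item By (F3), choose $r$ such that $f$ depends only on $B(o,r)$ and $|\nu_U(f)-\nu(f)|\leq\delta$ for every finite $U\supseteq B(o,r)$.
\item By (F2), choose $R\geq r$ such that $\WUSF\bigl(B(o,r)\not\subseteq U_{B(o,R)}\bigr)<\delta$.
\item This event is local, so by (F1) we can choose $L\geq R$ such that it has probability at most $\delta$ for the uniform forest on any finite set containing $B(o,L)$.
\end{itemize}
Let $T$ be uniform on $\cT_\Lambda$, so that $h=\beta_{\Lambda,0}(T)$ has law $\nu_\Lambda$. Put $M=|B(o,2R+1)|$. By greedy colouring, we can divide $\Lambda^L$ into $M$ classes so that distinct vertices of the same class are at distance at least $2R+2$.

Fix a class $I$, and let $K=\bigcup_{x\in I}B(x,R)$ and $U=U_K(T)$. Each edge touches at most one of these balls. Since pasts are connected, $U\cap B(x,R)=U_{B(x,R)}(T)$ for every $x\in I$. Call $x\in I$ \emph{bad} if $B(x,r)\not\subseteq U_{B(x,R)}(T)$, and let $N$ be the number of bad vertices. Then $\mathbb{E}N\leq\delta|I|$. Moreover, $N$ is a function of the edge set that changes by at most $1$ when one edge is added or removed. Applying (F4) with $k=|\Lambda|+1\leq2|\Lambda|$ gives
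\[
\mathbb{P}(N\geq\delta|I|+a)\leq e^{-a^2/(16|\Lambda|)}.
\]

Now condition on $U$, which determines the bad vertices. By Lemma~\ref{lem:outside}, the law of $h|_U$ is $\nu_U$, which is the product of the measures $\nu_{U\cap B(x,R)}$ over $x\in I$. As $x$ ranges over the vertices of $I$ that are not bad, the variables $f_x$ are therefore independent, with means within $\delta$ of $\nu(f)$. By Hoeffding's inequality, their sum differs from its mean by more than $a$ with probability at most $2e^{-2a^2/|\Lambda|}$. Each bad vertex contributes an error of at most $1$, and so
\[
\mathbb{P}\Bigl(\Bigl|\sum_{x\in I}\bigl(f_x-\nu(f)\bigr)\Bigr|>2\delta|I|+2a\Bigr)\leq3e^{-a^2/(16|\Lambda|)}.
\]
Taking $a=\delta|\Lambda|/M$ and using a union bound over the classes proves the theorem, with $C=3M$ and $c=\delta^2/(16M^2)$.
\end{proof}

\subsection{An equivariant burning bijection}\label{sec:fiid}

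Like the anchored bijections of Gamlin and J\'arai \cite{GJ}, the coding below is built on a sequence of scales. We use an invariant hierarchy of finite cells in place of their sequence of sets about a fixed anchor, and use Lemma~\ref{lem:outside} to make the scales consistent.

\begin{proposition}\label{prop:fiid}
If $\Gamma$ is amenable and not virtually cyclic, then $\nu$ is a factor of i.i.d.
\end{proposition}

\begin{proof}
Take the partitions from (F5), and let $S_n$ be the set of vertices with a neighbour in a different cell of the $n$th partition. The sets $S_n$ decrease to the empty set, and every component of $V\setminus S_n$ is finite. Let $T\sim\WUSF$ be independent of these sets. By (F5), it suffices to construct a sample of $\nu$ as a measurable equivariant function of $T$ and $(S_n)$. We condition on $(S_n)$ throughout.

\medskip

We first define bijections $\Phi_n^\Lambda:\cT_\Lambda\to\cR_\Lambda$ for all finite sets $\Lambda$, by induction on $n$. Set $\Phi_1^\Lambda=\beta_{\Lambda,0}$. Given $\tau\in\cT_\Lambda$, let $U=U_{\Lambda\setminus S_n}(\tau)$, and let $t$ be the delay on $\partial U$ provided by Lemma~\ref{lem:outside}(2). Form $\tilde\tau$ from $\tau$ by replacing $\tau|_U$ with
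\[
\beta_{U,t}^{-1}\bigl(\Phi_n^U(\tau|_U)\bigr).
\]
By Lemma~\ref{lem:outside}(1), the map $\tau\mapsto\tilde\tau$ permutes each set of forests with given values of $U$ and $\tau|_{\Lambda\setminus U}$. Hence $\Phi_{n+1}^\Lambda(\tau)=\beta_{\Lambda,0}(\tilde\tau)$ defines a bijection. By Lemma~\ref{lem:outside}(2), it satisfies
\begin{equation}\label{eq:consistent}
\Phi_{n+1}^\Lambda(\tau)|_U=\Phi_n^U(\tau|_U).
\end{equation}
By induction, each $\Phi_n^\Lambda$ acts separately on the components of $\Lambda$, and depends equivariantly on $\Lambda$ and the sets $(S_m)$.

\medskip

We now apply these maps to $T$. Let $V_n=\{x:\Past(x)\cap S_n=\emptyset\}$. The components of $V_n$ are finite, and $V_n\uparrow V$ because pasts are finite. Define $h^n$ on $V_n$ by setting $h^n|_\Lambda=\Phi_n^\Lambda(T|_\Lambda)$ for each component $\Lambda$ of $V_n$.

A component $\Lambda$ of $V_{n+1}$ contains the whole past of each of its vertices. Therefore $U_{\Lambda\setminus S_n}(T|_\Lambda)=\Lambda\cap V_n$, which is a union of components of $V_n$. It follows from \eqref{eq:consistent} that $h^{n+1}$ extends $h^n$. The functions $h^n$ thus define a sandpile $h$ on $V$, which is a measurable equivariant function of $T$ and $(S_n)$.

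\medskip

It remains to identify the law of $h$. For $n$ large enough that $o\notin S_n$, let $K_n$ be the component of $o$ in $V\setminus S_n$. Then $U^n=U_{K_n}(T)=V_n\cap K_n$ is a union of components of $V_n$, so that $h|_{U^n}=\Phi_n^{U^n}(T|_{U^n})$. By Corollary~\ref{cor:outside}, the conditional law of $h|_{U^n}$ given $U^n$ is $\nu_{U^n}$. Since $U^n\uparrow V$ almost surely, (F3) shows that $h$ has law $\nu$.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(\Lambda_n)$ be a F{\o}lner sequence, so that $|\Lambda_n^L|=(1-o(1))|\Lambda_n|$ for each fixed $L$. We first check, by a standard argument, that $\nu$ has maximal entropy. If $\mu$ is any invariant measure on $\cR$, then $\mu|_\Lambda$ is supported on $\cR_\Lambda$, and so
\begin{equation}\label{eq:upper}
\ent(\mu)\leq\liminf_{n\to\infty}\frac{\log|\cR_{\Lambda_n}|}{|\Lambda_n|}.
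\end{equation}
For a finite non-empty set $K$, the translates $xK$ with $x\in\Lambda_nK^{-1}$ cover each vertex of $\Lambda_n$ exactly $|K|$ times. Shearer's inequality gives
\[
|K|\log|\cR_{\Lambda_n}|\leq\sum_{x\in\Lambda_nK^{-1}}H\bigl(\nu_{\Lambda_n}|_{xK\cap\Lambda_n}\bigr).
\]
There are $(1+o(1))|\Lambda_n|$ terms, and they are uniformly bounded. By (F3), the terms with $x\in\Lambda_n^L$ are arbitrarily close to $H(\nu|_K)$ when $L$ is large. Hence $\limsup_n|\Lambda_n|^{-1}\log|\cR_{\Lambda_n}|\leq H(\nu|_K)/|K|$. Letting $K$ run along the F{\o}lner sequence and using \eqref{eq:upper}, we find that $\nu$ has maximal entropy and that $\ent(\nu)=\lim_n|\Lambda_n|^{-1}\log|\cR_{\Lambda_n}|$.

\medskip

Now let $\mu$ be any measure of maximal entropy. The relative entropy of $\mu|_{\Lambda_n}$ with respect to $\nu_{\Lambda_n}$ is
\[
D_n=\log|\cR_{\Lambda_n}|-H(\mu|_{\Lambda_n})=o(|\Lambda_n|).
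\]
Fix a local function $f$ with values in $[0,1]$ and a number $\varepsilon>0$. Let $A_n$ be the event in Theorem~\ref{thm:conc} for $\Lambda=\Lambda_n$. Relative entropy cannot increase when we retain only the indicator of $A_n$, so for large $n$ we have
\[
\mu(A_n)\leq\frac{D_n+\log2}{\log(1/\nu_{\Lambda_n}(A_n))}\leq\frac{D_n+\log2}{c|\Lambda_n|-\log C}\longrightarrow0.
\]
(If $\nu_{\Lambda_n}(A_n)=0$, then $\mu(A_n)=0$.) Since $\mu(f_x)=\mu(f)$ for every $x$, taking expectations under $\mu$ gives
\[
|\Lambda_n^L|\cdot|\mu(f)-\nu(f)|\leq\bigl(\varepsilon+\mu(A_n)\bigr)|\Lambda_n|.
\]
Letting $n\to\infty$ and then $\varepsilon\downarrow0$ shows that $\mu(f)=\nu(f)$. Hence $\mu=\nu$.

Finally, $\nu$ is a factor of i.i.d.\ by Proposition~\ref{prop:fiid}. On $\Z^d$, every finite-valued factor of an i.i.d.\ process is isomorphic to a Bernoulli shift \cite{OW87}, which completes the proof.
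\end{proof}

\end{document}
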